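# A fundamental lemma for graded Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a fundamental lemma for all principal $\mathbb Z/m\mathbb Z$-gradings of semisimple Lie algebras over local fields of tame residue characteristic. For a (GIT) stable grading, it says that the orbital integrals of the graded Lie algebra and those of its Langlands dual are Fourier transforms of each other. The proof is local and uniform in the type.

**Contents.** 1. Introduction. 2. Recollections and notations. 3. General strategy. 4. Main results. 5. Transversal deformations. 6. Counting lifts. 7. Duality on the punctured spectrum.

## 1. Introduction

This paper is about Langlands duality for $\mathbb Z/m\mathbb Z$-graded Lie algebras. Let $G$ be a semisimple group with an automorphism $\theta$ of order $m$, let $\mathfrak g=\bigoplus\mathfrak g_i$ be the resulting grading, and put $K=G^\theta$. Suppose first that the grading is GIT stable, so that a general element of $\mathfrak g_1$ is regular semisimple and has a finite abelian stabiliser $I\subset K$.

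Vilonen and Xue [VX] regard the characters of $I$ as elements of the dual group $\check G$. They predicted that the corresponding endoscopic groups control the Hecke algebras which parametrise cuspidal character sheaves on $\mathfrak g_1$ (see also [LTVX]). Xue [X] completed the verification, case by case. This suggests that graded Lie algebras have a theory of endoscopy of their own. In the ungraded setting the basic identity of that theory is the fundamental lemma, proved by Ngô [N]. We formulate and prove its graded version.

Let $F$ be a non-archimedean local field of any characteristic, with ring of integers $\mathcal O$ and residue field $k$ of order $q$ and characteristic $p$. We assume throughout that $p$ divides neither $m$ nor the order of the automorphism group of the root system. Fix an integral value $a$ of the invariant polynomials on $\mathfrak g_1$, with nonzero discriminant. The $F$-points of the stack $[\mathfrak g_1/K]$ above $a$ are classified by $\xi\in H^1(F,I)$, with the Kostant section as origin. Let $n_G(a,\xi)$ be the number of integral models of the point $\xi$; it is an orbital integral of the characteristic function of $\mathfrak g_1(\mathcal O)$. The group $\check G$ also has a stable grading of order $m$, whose stabiliser $\check I$ is Cartier dual to $I$. We prove (Corollary 4.2) that
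$$
n_{\check G}(a,\tau)=\frac1{|I(F)|}\sum_{\xi\in H^1(F,I)}\langle\xi,\tau\rangle\,n_G(a,\xi),\qquad \tau\in H^1(F,\check I). \tag{1.1}
$$

Our main result, Theorem 4.1, does not require stability. It applies whenever $\mathfrak g_1$ contains regular nilpotent and regular semisimple elements, in particular to all quasi-split symmetric pairs. It identifies every nonzero $\kappa$-orbital integral on $\mathfrak g_1$ with a weighted stable orbital integral on a graded subalgebra of $\check{\mathfrak g}$.

For $m=1$ the theorem is a local form of the identity from which Groechenig, Wyss and Ziegler [GWZ] deduce Ngô's results, and we claim no novelty for the statement. For the stable $\mathbb Z/3\mathbb Z$-grading of $G_2$, (1.1) amounts to the tame case of O'Dorney's local reflection theorem for binary cubic forms [O1], which underlies the Ohno–Nakagawa identities [Na]. The idea of writing such identities as Fourier transforms on Galois cohomology is O'Dorney's. In [O2] he treats pairs of ternary quadratic forms, conjectures a reflection theorem for pairs of $n$-ary forms with $n$ odd, and proves it for odd cubefree discriminant. Corollary 4.3 gives the local identity for every monic resolvent when $p>n$. An endoscopic fundamental lemma for a family of unitary symmetric pairs is due to Leslie [L]. We know of no earlier result for general gradings.

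In outline, we deform $a$ over the two-dimensional local ring $\mathcal O[[u]]$, on which roots of unity act by rotating $u$. We show that an orbital integral is the average, over all deformations, of the number of certain torsors on the punctured spectrum of this ring. For almost every deformation, the numbers for $G$ and $\check G$ are related by Poincaré duality. Two ideas come from [GWZ], where they are applied to Hitchin systems: counting fixed points by integrating over twisted arcs, and comparing dual groups by playing an isogeny against a duality. We use no global curve, so the argument applies directly to $p$-adic fields.

We treat only the characteristic function of $\mathfrak g_1(\mathcal O)$, and only tame primes. We do not derive the Hecke algebra statement of [VX, X] from our theorem, nor do we compare our normalisations with those of [L].

The remaining sections are arranged as follows. Section 2 fixes notation and defines the orbital integrals. Section 3 states the two propositions on which the proof rests, and §4 deduces the main results from them. The first proposition is proved in §§5–6 and the second in §7.

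## 2. Recollections and notations

From now on $G$ is a semisimple group scheme over $\mathcal O$ with a pinning, not necessarily split, with maximal torus $T$ and Weyl group $W$. Let $n_0$ be the order of the automorphism group of its root system, so that $p\nmid mn_0$. Let $\varpi$ be a uniformiser of $F$. Invariants under $\mu_N$ are always taken in the sense of group schemes.

### 2.1. Principal gradings

Fix a homomorphism $\vartheta$ from $\mu_m$ to the group scheme of pinned automorphisms of $G$. Put
$$\theta(z)=\operatorname{Ad}\rho^\vee(z)\circ\vartheta(z),\qquad z\in\mu_m,$$
where $\rho^\vee$ is half the sum of the positive coroots. The resulting grading of $\mathfrak g$ is called *principal*. Geometrically, every stable grading is of this form [RLYG], and so is every quasi-split involution.

Let $\check G$ be the pinned group scheme over $\mathcal O$ with the dual root datum. It inherits $\vartheta$, and hence a principal grading. A check on a symbol denotes the corresponding object for $\check G$.

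Let $V$ be $\mathfrak g$ with $z\in\mu_m$ acting by $z^{-1}\theta(z)$, so that $V^{\mu_m}=\mathfrak g_1$. Let $\chi:V\to\mathfrak C=\mathfrak t/W$ be the adjoint quotient, $\Delta$ the discriminant, and $\mathfrak c=\mathfrak C^{\mu_m}$. Fix a symmetric form on $X_*(T)$ which is invariant under the automorphisms of the root datum and perfect over $\mathbb Z[1/n_0]$. It identifies $\mathfrak C$ with $\check{\mathfrak C}$ equivariantly, and the two discriminants then differ by a unit.

### 2.2. Regular centralisers

We use the following facts; see [DG] and [N, §§1–2], and [Ri, BC] for general base rings.

**(R1)** The Kostant section of $\chi$ attached to the pinning can be chosen $\mu_m$-equivariant. It makes $\mathfrak C$ a linear representation of $\mu_m$.

**(R2)** There is a smooth affine commutative group scheme $J$ over $\mathfrak C$, with a homomorphism $\iota:\chi^*J\to G$ that is an isomorphism onto the centraliser at regular elements. The Kostant section identifies $[V^{\rm reg}/G]$ with the classifying stack of $J$, equivariantly. For regular $X$ the sequence
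$$0\to\operatorname{Lie}J_{\chi(X)}\to\mathfrak g\xrightarrow{[\,\cdot\,,X]}V\xrightarrow{d\chi_X}\mathfrak C\to0$$
is exact.

**(R3)** $J$ is an open subgroup of $(\operatorname{Res}_{\mathfrak t/\mathfrak C}T)^W$, with equality where $\Delta\ne0$. Over that locus $J$ and $\check J$ are therefore dual tori. At the image of a point of $\mathfrak t$ lying on a single root hyperplane $\alpha=0$, the fibre of $J$ is the preimage of $\ker\alpha\subset T^{s_\alpha}$.

**(R4)** The hypersurface $\Delta=0$ in $\mathfrak g$ is generically smooth. Both $\Delta$ and $d\Delta$ vanish at every irregular element.

Fix $a\in\mathfrak c(\mathcal O)$ with $\Delta(a)\ne0$. Let $J_a=a^*J$, let $T_a$ be its generic fibre, and put
$$\Lambda=X_*(T_a),\qquad I=T_a^{\mu_m},\qquad\Phi=\pi_0(I).$$
Then $\check\Lambda$ is dual to $\Lambda$, and $X^*(I)$ is the group of coinvariants $\check\Lambda_\theta$. The grading is stable exactly when $I$ is finite.

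### 2.3. Orbital integrals

Let $N=rm$ with $p\nmid r$, and let $\Gamma=\mu_N$ act on all the objects above through $z\mapsto z^r$. For stable gradings one may take $r=1$.

A *Higgs bundle* on a scheme with $\Gamma$-action is an equivariant $G$-torsor $E$ with an invariant section $\phi$ of $V^E=E\times^GV$. By (R2), the Higgs bundles on $\operatorname{Spec}F$ with invariant $a$ are classified by the group $H^1_\Gamma(F,T_a)$ of equivariant $T_a$-torsors. Each has automorphism group $I(F)$. The torsors with a geometric fixed point form the subgroup $H^1(F,I)$.

Let $x=(E,\phi)$ be a Higgs bundle on $\operatorname{Spec}\mathcal O$ with invariant $a$. Its adjoint bundle has a $\mathbb Z/N\mathbb Z$-grading $\mathfrak g^E=\bigoplus\mathfrak g^E_i$, with $\phi\in\mathfrak g^E_r$. Put
$$w(x)=\tfrac12\sum_{0<i<r}\operatorname{length}\operatorname{coker}\big(\operatorname{ad}\phi:\mathfrak g^E_{-i}\to\mathfrak g^E_{r-i}\big).$$
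This is finite because $\mu_r$ acts trivially on $T_a$.

There are finitely many $x$ up to isomorphism. Indeed, there are finitely many $E$, by Hensel's lemma. For each $E$, the possible $\phi$ form a compact set, in which the orbits of $\operatorname{Aut}E$ are open by (R2).

Normalise the Haar measure on $I(F)$ by giving volume one to the Sylow pro-$p$ subgroup of $J_a(\mathcal O)^\Gamma$, and put $\nu=\operatorname{vol}J_a(\mathcal O)^\Gamma$. For a stable grading this is the counting measure. For $\xi\in H^1_\Gamma(F,T_a)$ define
$$O_G(a,\xi)=\sum_{x}\frac{q^{w(x)}}{\operatorname{vol}\operatorname{Aut}(x)},$$
where $x$ runs over the isomorphism classes with generic fibre $\xi$.

Suppose that $\xi\in H^1(F,I)$. Then $E$ is étale locally trivial as an equivariant torsor, because conjugacy classes of elements of order prime to $p$ in $G\rtimes\langle\vartheta\rangle$ are the same in the two geometric fibres. So $x$ is an $\mathcal O$-point of $[\mathfrak g_1/K]$, and $w(x)=0$. If $K$ is connected and $\xi$ is represented by $\gamma\in\mathfrak g_1(F)$, then
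$$O_G(a,\xi)=\int_{I(F)\backslash K(F)}\mathbf 1_{\mathfrak g_1(\mathcal O)}(g^{-1}\gamma)\,dg,\qquad\operatorname{vol}K(\mathcal O)=1.$$
For general $\xi$, the number $O_G(a,\xi)$ is an orbital integral, weighted by $q^w$, for the $\mathbb Z/m\mathbb Z$-graded subalgebra $\bigoplus_i\mathfrak g^E_{ri}$. This subalgebra is the centraliser of a semisimple element of $G$.

Let $D$ be the kernel of $H^1(F,I)\to H^1(F,\Phi)$. For a character $\kappa$ of $H^1(F,I)$, the $\kappa$-orbital integral and the stable orbital integrals are
$$O^\kappa_G(a)=\sum_{\xi\in H^1(F,I)}\kappa(\xi)\,O_G(a,\xi),\qquad SO_G(a,\xi)=\sum_{\xi'\in\xi+D}O_G(a,\xi').$$

### 2.4. Tame tori and the characters $\kappa_\tau$

Consider a torus over a henselian discretely valued field, with cocharacter lattice $\Lambda$. Suppose that inertia acts on $\Lambda$ through a cyclic group $\langle s\rangle$ of order invertible in the residue field. The Néron model then has component group $\Lambda_s$. We call its open subgroups with component groups $0$ and $(\Lambda_s)_{\rm tors}$ the *connected* and the *bounded* model. The bounded model is the fixed part of the Weil restriction of the torus with good reduction over a tame splitting extension. Up to a unipotent group, its special fibre is the group of multiplicative type with character group $\check\Lambda_s$. See [E] and [Ko, §7].

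Let $\Gamma$ act on $F((u))$ with $u$ of weight one, and put $\pi=u^N$ and $\mathbb K=F((\pi))$. By pull-back and descent, $\check T_a$ defines a torus $\check{\mathbb T}$ over $\mathbb K$, and an equivariant torsor defines a $\check{\mathbb T}$-torsor. Such a torsor splits over an unramified extension of $\mathbb K$, so passing to the component group gives a *residue* map. Write $\tau\mapsto\kappa_\tau$ for the composite
$$H^1_\Gamma(F,\check T_a)\to H^1(\mathbb K,\check{\mathbb T})\to H^1(F,\check\Lambda_\theta)=H^1(F,X^*(I)).$$
By Tate–Nakayama duality, the last group is the character group of $H^1(F,I)$.

If $I$ is finite, then $\check{\mathbb T}$ has no unramified subtorus, and its component group is $\check I$. This identifies $\check I$ with the Cartier dual $X^*(I)$ of $I$. For $m=2$ it is the natural pairing between $T_a[2]$ and $\check T_a[2]$.

## 3. General strategy

Let $R=\mathcal O[[u]]$, with maximal ideal $\mathfrak m$, and let $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$. The equation $u=0$ defines a closed point $\eta=\operatorname{Spec}F$ of $U$. The space of deformations
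$$\mathbf C=\{b\in\mathfrak C(R)^\Gamma: b\equiv a \bmod u\}$$
is a coset of a compact group, and so carries a probability measure $db$.

Call $b$ *transversal* if $\Delta(b)$ and $\partial_u\Delta(b)$ have no common zero on $U$. By Nakayama's lemma the transversal deformations form an open subset $\mathbf C^{\rm tr}$. It is the same for $G$ and for $\check G$. For $b\in\mathbf C^{\rm tr}$ put
$$P_b=H^1_\Gamma(U,b^*J),$$
and write $y\mapsto y_\eta$ for the restriction map $P_b\to H^1_\Gamma(F,T_a)$.

The first step expresses orbital integrals as averages.

**Proposition 3.1.** *The groups $P_b$ are finite, and for every $\xi\in H^1_\Gamma(F,T_a)$ we have*
$$O_G(a,\xi)=\frac1\nu\int_{\mathbf C^{\rm tr}}\#\{y\in P_b:y_\eta=\xi\}\,db.$$

The second step compares the integrands. For a character $\kappa$ of $H^1(F,I)$, put
$$\Sigma_b(\kappa)=\frac1\nu\sum_{y\in P_b,\ y_\eta\in H^1(F,I)}\kappa(y_\eta).$$

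**Proposition 3.2.** *Let $b$ be transversal. For $\tau\in H^1_\Gamma(F,\check T_a)$ we have*
$$\Sigma_b(\kappa_\tau)=\frac{|\check\Phi(F)|}{\check\nu}\,\#\{y\in\check P_b:y_\eta\in\tau+\check D\}.$$
*If $n_0$ divides $r$ and $\kappa$ is not of the form $\kappa_\tau$, then $\Sigma_b(\kappa)=0$.*

## 4. Main results

### 4.1. The fundamental lemma

**Theorem 4.1.** *Let $\mathfrak g$ carry a principal $\mathbb Z/m\mathbb Z$-grading, with $p\nmid mn_0$, and let $a\in\mathfrak c(\mathcal O)$ have nonzero discriminant. For every $\tau\in H^1_\Gamma(F,\check T_a)$ we have*
$$O_G^{\kappa_\tau}(a)=|\check\Phi(F)|\cdot SO_{\check G}(a,\tau).$$
*If $n_0$ divides $r$, then $O^\kappa_G(a)=0$ for all other characters $\kappa$ of $H^1(F,I)$.*

*Proof.* Integrate Proposition 3.2 over $\mathbf C^{\rm tr}$, and apply Proposition 3.1 to $G$ and to $\check G$. ∎

### 4.2. Stable gradings

For a stable grading put $n_G(a,\xi)=|I(F)|\,O_G(a,\xi)$. This is the number of $\mathcal O$-points of $[\mathfrak g_1/K]$ equipped with an isomorphism of their generic fibre with a fixed point of class $\xi$.

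**Corollary 4.2.** *Identity (1.1) holds for every stable grading. Moreover $n_G(a,\xi)\le n_G(a,0)$ for all $\xi$.*

*Proof.* Here $\check\Phi=\check I$ and $\check D=0$. For $\tau\in H^1(F,\check I)$, the character $\kappa_\tau$ is the Tate pairing with $\tau$. This gives (1.1). Exchanging $G$ and $\check G$ shows that $n_G(a,\cdot)$ is the Fourier transform of a non-negative function, so it is largest at $0$. ∎

As an illustration, let $n\ge3$ be odd and let $f\in\mathcal O[x]$ be monic and separable of degree $n$. Suppose that $L=F[x]/(f)$ is a product of $s$ fields, and let
$$H=\ker\big(N_{L/F}:L^\times/L^{\times2}\to F^\times/F^{\times2}\big).$$
For $\delta\in H$, let $c(\delta)$ be the number of $\mathcal O[x]$-stable lattices in $L$ that are self-dual for the form $\operatorname{Tr}_{L/F}(\delta\alpha\beta/f'(x))$. Let $(\ ,\ )_L$ be the product of the Hilbert symbols of the factors of $L$.

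**Corollary 4.3.** *If $p>n$, then for all $\delta'\in H$,*
$$\sum_{\delta\in H}(\delta,\delta')_L\,c(\delta)=2^{s-1}c(\delta').$$

*Proof.* Translating $x$, we may assume that it has trace zero. Take the split involution of $G=SL_n$, so that $\check G=PGL_n$. As $n$ is odd, $K$ and $\check K$ are both $SO_n$, acting on traceless self-adjoint operators.

The Kostant point is multiplication by $x$ on $\mathcal O[x]/(f)$, with a unit multiple of the form for $\delta=1$. Its stabiliser is the norm one subgroup $I$ of $\operatorname{Res}_{L/F}\mu_2$. We have $H^1(F,I)=H$ and $|I(F)|=2^{s-1}$, and the Tate pairing is $(\ ,\ )_L$. Both $n_G$ and $n_{\check G}$ equal $c$. ∎

**Example 4.4.** For the stable $\mathbb Z/8\mathbb Z$-grading of $F_4$ we have $I=\mu_2$, and the invariant factors as $f_0f_1f_2f_3^2$ [X, §7]. Here $f_1=v^tXv$ and $f_2=\det X$, for a vector $v$ and a symmetric $2\times2$ matrix $X$. The class of a point in $F^\times/F^{\times2}$ is $-\det X$.

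Let $a$ have valuation one. An integral point reduces into one of the divisors $f_0=0$, $f_2=0$, $f_1=0$. These contribute, respectively, $1$ to each class of even valuation, $1$ to each class of odd valuation, and $2$ to the trivial class. Thus $n_G(a,\cdot)$ takes the values $3,1,1,1$. This function is its own Fourier transform, as the self-duality of $F_4$ requires.

## 5. Transversal deformations

In this section we describe the Higgs bundles over a transversal deformation, and show that the other deformations can be neglected.

**Lemma 5.1.** *Let $b$ be transversal. Every Higgs bundle on $\operatorname{Spec}R$ with invariant $b$ is regular on $U$. Restriction to $U$ identifies these Higgs bundles with the equivariant $b^*J$-torsors on $U$. Each has automorphism group $(b^*J)(R)^\Gamma$.*

*Proof.* The underlying $G$-torsor is trivial, by Lang's theorem and Hensel's lemma. So we may view $\phi$ in $\mathfrak g(R)$, and then $\partial_u\Delta(b)=d\Delta_\phi(\partial_u\phi)$. Regularity on $U$ follows from (R4).

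Conversely, $R$ is regular of dimension two, so every $G$-torsor on $U$ extends to $\operatorname{Spec}R$ [CS, Théorème 6.13]. Sections of affine schemes extend uniquely from $U$ to $\operatorname{Spec}R$. Hence Higgs fields, equivariant structures and morphisms extend as well. Now apply (R2). ∎

Until the end of §6, fix a Higgs bundle $x=(E,\phi_0)$ on $\operatorname{Spec}\mathcal O$ with invariant $a$. Give
$$\mathbf V=\phi_0+(uV^E[[u]])^\Gamma$$
its Haar probability measure. The adjoint quotient defines a map $\chi:\mathbf V\to\mathbf C$.

**Lemma 5.2.** *For almost all $\phi\in\mathbf V$, the deformation $\chi(\phi)$ is transversal.*

*Proof.* By Weierstrass preparation, it suffices to show that almost surely $\Delta(\phi)$ is nonzero modulo $\varpi$ and has no multiple zero $z\in\bar F$ with $|z|<1$.

The reduction of $\phi$ is uniformly distributed in a coset of a lattice in the $k((\pi))$-vector space $(V^E\otimes k((u)))^\Gamma$. On this space $\Delta$ is a nonzero polynomial, as one sees by extending scalars to $k((u))$. This proves the first assertion.

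For the second, let $Y$ be the free $\mathcal O$-module of invariant polynomials $\sum_{i=1}^{2N}X_iu^i$ with $X_i\in V^E$. By Fubini's theorem we may fix $\phi$ and consider $\phi+v$ for $v\in Y$. For $z\ne0$ the map
$$Y\otimes\bar F\to(V^E\otimes\bar F)^2,\qquad v\mapsto(v(z),v'(z))$$
is surjective, because the Wronskian of $u^i$ and $u^{i+N}$ is $Nu^{2i+N-1}$. By (R4), the equations $\Delta(X)=d\Delta_X(X')=0$ define a subvariety of codimension two in the target. So, for each $z\neq0$, the $v$ for which $z$ is a multiple zero have codimension two. The point $z=0$ is never a zero.

Fix $v_0\in Y$ and $\rho\in|\bar F^\times|$ with $\rho<1$. On a small rigid polydisc $B$ around $v_0$, Weierstrass preparation on $|u|\le\rho$ writes $\Delta(\phi+v)$ as a unit times a monic polynomial whose coefficients are analytic in $v$. The locus of pairs $(z,v)$ with $z$ a multiple zero has dimension less than $\dim B$, so it does not surject onto $B$. The discriminant of the monic polynomial is therefore a nonzero analytic function, and its zero set in $B(F)$ has measure zero. Countably many pairs $(\rho,B)$ suffice. ∎

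## 6. Counting lifts

In this section we prove Proposition 3.1.

A *lift of $x$ over $b$* is a Higgs bundle on $\operatorname{Spec}R$ with invariant $b$, together with an isomorphism of its restriction to $u=0$ with $x$. Let $\lambda_x(b)$ be the number of isomorphism classes of lifts. Let $G^E$ be the automorphism group scheme of the torsor $E$, and let $\mathbf G_0$ be the kernel of $G^E(R)^\Gamma\to G^E(\mathcal O)$.

Since $G$ is smooth and $\Gamma$ is linearly reductive, $E$ has a unique equivariant deformation to $R$, up to isomorphism. So $\lambda_x(b)$ is the number of $\mathbf G_0$-orbits in $\chi^{-1}(b)\subset\mathbf V$. We shall show that
$$\int_{\mathbf C^{\rm tr}}\lambda_x(b)\,db=q^{w(x)}. \tag{6.1}$$

### 6.1. The tangent complex

Let $\phi\in\mathbf V$ lie over a transversal $b$. Consider the complex of free $R$-modules, in degrees $0$ to $3$,
$$C:\qquad\operatorname{Lie}(b^*J)\to\mathfrak g^E\otimes R\xrightarrow{[\,\cdot\,,\phi]}V^E\otimes R\xrightarrow{d\chi_\phi}\mathfrak C\otimes R.$$
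Write $d$ for its differential. By Lemma 5.1 and (R2) it is exact on $U$. Hence $H^2(C)$ and $H^3(C)$ have finite length. Also $H^0(C)=H^1(C)=0$, since the first term and the kernel of $[\,\cdot\,,\phi]$ are reflexive and agree on $U$. For $n\ge0$ put $C_n=(u\mathfrak m^nC)^\Gamma$.

**Lemma 6.1.** *We have $|H^2(C_0)|/|H^3(C_0)|=q^{w(x)}$.*

*Proof.* The complex $(u^iC)^\Gamma$ consists of finite free modules over $S=\mathcal O[[\pi]]$ and has cohomology of finite length. Let $e_i$ be the alternating sum of these lengths. We must show that $e_1=w(x)$.

A perfect invariant form on $\mathfrak g^E$ identifies the dual of $V^E\otimes R$ with $\mathfrak g^E\otimes u^rR$, equivariantly, and makes $\operatorname{ad}\phi$ skew-adjoint. The transpose of $d\chi_\phi$ is an isomorphism onto the kernel of $\operatorname{ad}\phi$, again by reflexivity. Thus $\operatorname{Hom}_R(C,R)\cong u^rC[3]$.

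For a free equivariant $R$-module $M$, the $S$-dual of $(u^iM)^\Gamma$ is isomorphic to $(u^{1-i}\operatorname{Hom}_R(M,R))^\Gamma$. So the $S$-dual of $(u^iC)^\Gamma$ is $(u^{r+1-i}C)^\Gamma[3]$. By local duality over the two-dimensional regular ring $S$, dualising preserves the alternating sum of lengths. Hence $e_i=-e_{r+1-i}$, and
$$2e_1=e_1-e_r=\sum_{0<i<r}(e_i-e_{i+1}).$$
The subgroup $\mu_r$ acts trivially on $J_a$ and on $\mathfrak C$. For $0<i<r$, the complex $(u^iC/u^{i+1}C)^\Gamma$ therefore reduces to $\mathfrak g^E_{-i}\to\mathfrak g^E_{r-i}$, in degrees $1$ and $2$. So the sum equals $2w(x)$. ∎

### 6.2. Linearisation

By the Artin–Rees lemma and the exactness of $\Gamma$-invariants, there is an integer $c\ge1$ with the following property.

**(A)** For all $n\ge0$, every cocycle in $C_{n+c}$ is the coboundary of an element of $C_n$.

Choose equivariant formal coordinates at the identity in $b^*J$ and in $G^E$. They identify $C^0_n$ and $C^1_n$ with the groups $\mathbf J_n$ and $\mathbf G_n$ of invariant $R$-points congruent to $1$ modulo $u\mathfrak m^n$. The maps $\iota$, $g\mapsto g\phi-\phi$ and $v\mapsto\chi(\phi+v)-b$ become power series over $R$ with linear term $d$. This gives a second property.

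**(B)** On $C_i$, these three maps agree with $d$ modulo $C_{2i}$, and the group laws agree with addition modulo $C_{2i}$.

By Lemma 5.1, $\iota$ identifies $\mathbf J_0$ with the stabiliser of $\phi$ in $\mathbf G_0$. Here we use that $J_a(\mathcal O)\to G^E(\mathcal O)$ is injective, which can be checked over $F$.

**Lemma 6.2.** *For $n$ large, the following hold.*

1. *$\chi$ carries the Haar probability measure of $\phi+C^2_n$ to that of the open coset $b+dC^2_n$.*
2. *$\chi^{-1}(b)\cap(\phi+C^2_n)$ is contained in the orbit $\mathbf G_0\phi$.*
3. *This orbit meets exactly $[C^1_0:d^{-1}C^2_n]$ cosets of $C^2_n$.*

*Proof.* (1) For each $j\ge n$, choose representatives of $C^3_{j+c}/C^3_{j+c+1}$ and lift them to $C^2_j$ by (A). Expanding elements of $C^3_{n+c}$ in these representatives gives a map $\sigma:C^3_{n+c}\to C^2_n$ with $d\sigma=\mathrm{id}$. It satisfies $\sigma(z)-\sigma(z')\in C^2_j$ whenever $z-z'\in C^3_{j+c}$.

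Write $\chi(\phi+v)=b+dv+h(v)$ for $v\in C^2_n$. If $v-v'\in C^2_j$, then $h(v)-h(v')\in C^3_{j+n}$. So for $n>c$ the map $\psi(v)=v+\sigma(h(v))$ is an isometry of $C^2_n$ for the filtration. It permutes each finite quotient $C^2_n/C^2_j$, and so preserves the measure. Since $\chi(\phi+v)=b+d\psi(v)$, the claim follows.

(2) Suppose that $\chi(\phi+v)=b$, with $v\in C^2_i$ and $i>2c$. Then $dv\in C^3_{2i}$ by (B). Applying (A) twice, we find $g\in C^1_{i-c}$ with $v\equiv dg$ modulo $C^2_{2i-c}$. By (B), $g^{-1}(\phi+v)\in\phi+C^2_{2i-2c}$. Iterate and pass to the limit.

(3) Let $\mathbf S\subset\mathbf G_0$ be the stabiliser of the coset $\phi+C^2_n$. We claim that for $n$ large
$$\iota^{-1}(\mathbf G_{n-c})\subset\mathbf J_{n-2c},\qquad\mathbf S\subset\iota(\mathbf J_0)\,\mathbf G_{n-c}. \tag{6.2}$$
By compactness, for $n$ large the two groups on the left lie in $\mathbf J_{3c}$ and in $\iota(\mathbf J_0)\mathbf G_{3c}$ respectively. We improve these bounds step by step.

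Let $j\in\mathbf J_i$ with $i\ge3c$ and $\iota(j)\in\mathbf G_{n-c}$. Then $dj\in C^1_{\min(n-c,2i)}$ by (B). By (A) and the injectivity of $d$ on $C^0$, we get $j\in\mathbf J_{\min(n-2c,\,2i-c)}$. Iterating gives the first inclusion.

Let $g\in\mathbf S\cap\mathbf G_i$ with $3c\le i<n-c$. Then $dg\in C^2_{\min(n,2i)}$. Applying (A) twice, we find $j\in C^0_{i-c}$ with $g\equiv dj$ modulo $C^1_{\min(n,2i)-c}$. By (B), $\iota(j)^{-1}g\in\mathbf G_{\min(n-c,\,2i-2c)}$. Iterating gives the second inclusion.

It follows from (6.2) that
$$[\mathbf G_0:\mathbf S]=\frac{[\mathbf G_0:\mathbf S\cap\mathbf G_{n-c}]}{[\mathbf J_0:\iota^{-1}(\mathbf G_{n-c})]}.$$
Likewise, (A) gives
$$[C^1_0:d^{-1}C^2_n]=\frac{[C^1_0:d^{-1}C^2_n\cap C^1_{n-c}]}{[C^0_0:d^{-1}C^1_{n-c}]}.$$
The congruence subgroups have the same indices as their linear counterparts. For $n\ge3c$, (B) and (6.2) show that the two numerators agree, and so do the two denominators. ∎

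### 6.3. Proof of Proposition 3.1

Let $b$ be transversal. By Lemma 6.2(2), the compact set $\chi^{-1}(b)$ consists of finitely many orbits. Choose $n\ge c$ so large that Lemma 6.2 holds for each of them, and that distinct orbits meet distinct cosets of $C^2_n$. By compactness, the cosets that meet $\chi^{-1}(b)$ cover the preimage of a neighbourhood of $b$.

By parts (1) and (3) of the lemma, the image of the measure of $\mathbf V$ has constant density near $b$. The orbit of $\phi$ contributes
$$\frac{[C^1_0:d^{-1}C^2_n]\,[C^3_0:dC^2_n]}{[C^2_0:C^2_n]} \tag{6.3}$$
to this density. Let $Z$ be the group of cocycles in $C^2_0$. By (A) we have $Z\cap C^2_n\subset dC^1_0$, and therefore
$$[C^1_0:d^{-1}C^2_n]=[dC^1_0:Z\cap C^2_n],\qquad[C^2_0:C^2_n]=[Z:Z\cap C^2_n]\,[dC^2_0:dC^2_n].$$
So (6.3) equals $|H^3(C_0)|/|H^2(C_0)|$, which is $q^{-w(x)}$ by Lemma 6.1.

Thus $\lambda_x$ is locally constant on $\mathbf C^{\rm tr}$, and the density there is $q^{-w(x)}\lambda_x$. By Lemma 5.2 its integral is $1$. This proves (6.1).

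The group $\operatorname{Aut}(x)$ acts on the lifts of $x$ over $b$. By Lemma 5.1, its orbits are the $y\in P_b$ whose restriction to $u=0$ is isomorphic to $x$. Each stabiliser is the image of $(b^*J)(R)^\Gamma$, which is $J_a(\mathcal O)^\Gamma$ by smoothness. The number of these $y$ is therefore
$$\nu\,\lambda_x(b)/\operatorname{vol}\operatorname{Aut}(x).$$
As there are finitely many $x$, the group $P_b$ is finite. Summing over the $x$ with generic fibre $\xi$ and using (6.1) gives the proposition. ∎

## 7. Duality on the punctured spectrum

In this section we prove Proposition 3.2. Fix a transversal $b$.

Let $X=U/\Gamma$ be the punctured spectrum of $\mathcal O[[\pi]]$. It is regular of dimension one, and its completed local ring at the image $i:\eta\to X$ of $\eta$ is $F[[\pi]]$. Let $\mathcal J$ be the étale sheaf on $X$ of invariant sections of $b^*J$. It is a model of a tame torus, and at $\eta$ it is the bounded model. Evaluation at $u=0$ gives a map $\mathcal J\to i_*I$.

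Let $\mathcal J^0$ and $\mathcal N$ agree with $\mathcal J$ away from $\eta$, and be the connected model and the full Néron model at $\eta$, respectively. For the dual group we have exact sequences
$$0\to\check{\mathcal J}^0\to\check{\mathcal J}\to i_*\check\Phi\to0,\qquad0\to\check{\mathcal J}^0\to\check{\mathcal N}\to i_*\check\Lambda_\theta\to0. \tag{7.1}$$

### 7.1. Local duality

Away from $\eta$, the next lemma is the observation behind the duality of Prym varieties in [DP].

**Lemma 7.1.** *At each closed point of $X$, one of $\mathcal J$ and $\check{\mathcal J}^0$ is the bounded model and the other is the connected model.*

*Proof.* This is clear at $\eta$ and wherever $\Delta(b)\ne0$. At a zero of $\Delta(b)$, transversality implies that the pull-back of $\mathfrak t\to\mathfrak C$ is regular, with inertia group generated by a reflection $s_\alpha$. So the pull-back of $(\operatorname{Res}T)^W$ is the bounded model.

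By (R3), $\mathcal J$ is connected there if $\ker\alpha$ is connected, that is, if $\alpha$ is primitive in $X^*(T)$. It is the bounded model if $\ker\alpha=T^{s_\alpha}$, that is, if $\alpha^\vee$ is primitive in $X_*(T)$. Since $\langle\alpha,\alpha^\vee\rangle=2$, at least one of these holds. Passing to $\check G$ exchanges the two conditions. ∎

Let $\ell\ne p$ be a prime. For one of the sheaves $A$ above, let $M_n(A)$ be the complex $A\xrightarrow{\ell^n}A$ in degrees $0$ and $1$. These form a constructible $\ell$-adic complex $M(A)$. Where $\mathcal J$ is a torus, $M(\mathcal J)$ is the local system $\Lambda\otimes\mathbb Z_\ell(1)$. Let $\mathbb D=R\mathcal Hom(-,\mathbb Z_\ell(2))$ on $X$.

**Lemma 7.2.** *We have $\mathbb DM(\mathcal J)\cong M(\check{\mathcal J}^0)$. Up to a scalar in $\mathbb Z_\ell^\times$, the dual of $M(\mathcal J)\to i_*M(I)$ is the boundary map*
$$i_*(\check\Lambda_\theta\otimes\mathbb Z_\ell)[-2]\to M(\check{\mathcal J}^0)$$
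*of the second sequence in (7.1).*

*Proof.* The two complexes agree where $\mathcal J$ is a torus. We compare their extensions across each remaining point $z$. Let $j$ be the inclusion of the complement of $z$, and let $s$ generate the inertia action. By Lemma 7.1 and biduality, we may assume that $\mathcal J$ is bounded and $\check{\mathcal J}^0$ is connected at $z$. Put
$$\mathcal L=\check\Lambda\otimes\mathbb Z_\ell(1),\qquad Q=\check\Lambda_s\otimes\mathbb Z_\ell.$$

By Kummer theory, $M$ of the dual Néron model is $Rj_*\mathcal L$, and $R^1j_*\mathcal L=z_*Q$. The complex $M(\check{\mathcal J}^0)$ is the fibre of the canonical map $Rj_*\mathcal L\to z_*Q[-1]$.

On the other hand, by §2.4 the stalk of $M(\mathcal J)$ at $z$ is $R\operatorname{Hom}(Q,\mathbb Z_\ell(1))$. Dualise the triangle $j_!j^*\to\mathrm{id}\to z_*z^*$ for $M(\mathcal J)$, using $z^!\mathbb Z_\ell(2)=\mathbb Z_\ell(1)[-2]$. This exhibits $\mathbb DM(\mathcal J)$ as the fibre of some map $Rj_*\mathcal L\to z_*Q[-1]$. Such a map is determined by the endomorphism $\epsilon$ of $Q$ that it induces on $R^1j_*$. It remains to show that $\epsilon$ is an invertible scalar.

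Pass to the strict henselisation and fix the cyclic splitting extension. Then $\epsilon$ is natural in the lattice $\check\Lambda$. If $\check\Lambda$ is the group ring of $\langle s\rangle$, then $M$ of the bounded model is the direct image of $\mathbb Z_\ell(1)$ from a regular finite cover, and this sheaf is self-dual. Hence $\epsilon$ is an automorphism of $Q=\mathbb Z_\ell$. Every lattice is a quotient of a free module over the group ring, so $\epsilon$ is the same unit in general. ∎

### 7.2. Global duality

We use the following theorem. For a constructible complex $M$ of $\mathbb Z/\ell^n$-modules on $X$, cup product gives a perfect pairing of finite groups
$$H^t(X,M)\times H^{4-t}(X,\mathbb DM)\to H^4(X,\mu_{\ell^n}^{\otimes2})\cong\mathbb Z/\ell^n, \tag{7.2}$$
where $\mathbb D$ is now taken with values in $\mu_{\ell^n}^{\otimes2}$. The Gysin map from $H^2(F,\mu_{\ell^n})$ to the last group is an isomorphism. This is local duality for the regular two-dimensional ring $\mathcal O[[\pi]]$ [ILO, Exposé XVII], combined with duality for the finite field $k$; see also [S].

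Let $A$ be $\mathcal J$ or $\check{\mathcal J}^0$. The group $A(X)$ is an extension of a finite group by a pro-$p$ group. Write $\nu(A)$ for the index of its Sylow pro-$p$ subgroup. Since $\mathcal J(X)=(b^*J)(R)^\Gamma$, we have $\nu(\mathcal J)=\nu$.

An equivariant torsor on $U$ has an invariant section étale locally on $X$ exactly when its fibre at $\eta$ has a geometric fixed point. Hence
$$H^1(X,\mathcal J)=\{y\in P_b:y_\eta\in H^1(F,I)\}. \tag{7.3}$$
By Proposition 3.1 and (7.1), both groups $H^1(X,A)$ are finite.

**Lemma 7.3.**

1. *We have $|H^1(X,\mathcal J)|/\nu(\mathcal J)=|H^1(X,\check{\mathcal J}^0)|/\nu(\check{\mathcal J}^0)$.*
2. *A class $\kappa\in H^1(F,\check\Lambda_\theta)$ lifts to $H^1(X,\check{\mathcal N})$ if and only if, as a character, it is trivial on the image of $H^1(X,\mathcal J)$ in $H^1(F,I)$.*

*Proof.* (1) The form of §2.1 gives isogenies in both directions between the two generic tori. The finite component groups are killed by $n_0$. So there are maps between $\mathcal J$ and $\check{\mathcal J}^0$ in both directions whose composites are a power of $n_0$. This proves the $p$-part of (1). For $\ell\ne p$, it shows that $M=M(\mathcal J)$ and $M'=M(\check{\mathcal J}^0)$ become isomorphic over $\mathbb Q_\ell$.

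Write $T_\ell$ for the Tate module. There are exact sequences
$$0\to\varprojlim H^{t-1}(X,A)/\ell^n\to H^t(X,M(A))\to T_\ell H^t(X,A)\to0. \tag{7.4}$$
They show that $H^0(X,M(A))=0$ and that $H^1(X,M(A))$ is finite, of order the $\ell$-part of $\nu(A)$. By (7.2) and Lemma 7.2, the cohomology in degrees at least $3$ is finite too.

The complex $R\Gamma(X,M(A))$ is the fibre of $\mathrm{Fr}-1$ acting on a perfect complex of $\mathbb Z_\ell$-modules, namely the cohomology of the punctured strict henselisation. So the alternating sum of its ranks is zero, and $H^2(X,M(A))$ is also finite. By (7.4), $T_\ell H^2(X,A)=0$, and $H^2(X,M(A))$ is the $\ell$-part of $H^1(X,A)$.

Let $h^t$ and $h'^t$ be the orders of $H^t(X,M)$ and $H^t(X,M')$. The alternating product of the $h^t$ is determined by the determinant of $\mathrm{Fr}-1$ over $\mathbb Q_\ell$, so it equals the alternating product of the $h'^t$. Duality gives $h^t=h'^{\,5-t}$. The two products are thus
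$$\frac{h^2/h^1}{h'^2/h'^1}$$
and its inverse. Hence both are $1$, which is the $\ell$-part of (1).

(2) The group $H^1(F,\check\Lambda_\theta)$ has order prime to $p$, so we may assume that $\kappa$ is $\ell$-primary. It lifts if and only if its boundary $\partial\kappa\in H^2(X,\check{\mathcal J}^0)$ vanishes.

The $\ell$-primary torsion of $H^2(X,\check{\mathcal J}^0)$ is finite, because its $\ell$-torsion is finite and its Tate module is zero. So $\partial\kappa=0$ if and only if its image in $H^3(X,M_n(\check{\mathcal J}^0))$ vanishes for all $n$. By (7.2), this says that the image is orthogonal to $H^1(X,M_n(\mathcal J))$.

The latter group surjects onto $H^1(X,\mathcal J)[\ell^n]$. By Lemma 7.2, the pairing of $\partial\kappa$ with a class above $y$ is computed at $\eta$. Up to a unit, it is the Tate–Nakayama pairing of $\kappa$ with $y_\eta$. ∎

### 7.3. Proof of Proposition 3.2

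By (7.3) and Lemma 7.3(2),
$$\Sigma_b(\kappa)=\begin{cases}|H^1(X,\mathcal J)|/\nu&\text{if $\kappa$ lifts to $H^1(X,\check{\mathcal N})$,}\\0&\text{otherwise.}\end{cases} \tag{7.5}$$
We have $H^1(X,\check{\mathcal N})=H^1(X\setminus\eta,\check{\mathcal J})$, and the map from this group to $H^1(F,\check\Lambda_\theta)$ is restriction to $\mathbb K$ followed by the residue map of §2.4. Here we use that, over $F[[u]]$, the torus $b^*\check J$ and its equivariant torsors are determined by their special fibres.

Let $\check P_b(\tau)=\{y\in\check P_b:y_\eta\in\tau+\check D\}$. We claim that this set is nonempty exactly when $\kappa_\tau$ lifts.

The group $\check D$ is the image of $H^1(F,\check I^0)=H^1(F[[\pi]],\check{\mathcal J}^0)$. By (7.1), its image in $H^1(\mathbb K,\check{\mathbb T})$ is the kernel of the residue map. So any $y\in\check P_b(\tau)$ restricts on $X\setminus\eta$ to a lift of $\kappa_\tau$. Conversely, let $y'$ be a lift. After changing $\tau$ by an element of $\check D$, the torsors $y'$ and $\tau$ agree over $\mathbb K$. Gluing the pull-back of $y'$ to $U\setminus\eta$ with the pull-back of $\tau$ to $F[[u]]$ gives an element of $\check P_b(\tau)$. This proves the claim.

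When it is nonempty, $\check P_b(\tau)$ is a coset of the kernel of $H^1(X,\check{\mathcal J})\to H^1(F,\check\Phi)$. By the first sequence in (7.1) and Lemma 7.3(1), its cardinality is
$$\frac{|H^1(X,\check{\mathcal J}^0)|}{|\check\Phi(F)|}\cdot\frac{\check\nu}{\nu(\check{\mathcal J}^0)}=\frac{\check\nu}{|\check\Phi(F)|}\cdot\frac{|H^1(X,\mathcal J)|}{\nu}.$$
Comparing with (7.5) gives the first assertion of the proposition.

Finally, suppose that $n_0$ divides $r$ and that $\Sigma_b(\kappa)\ne0$. Then $\kappa$ is the residue of a class in $H^1(\mathbb K,\check{\mathbb T})$. This group is killed by $n_0$, so the class comes from a $\check{\mathbb T}[n_0]$-torsor. Such a torsor is tame and becomes unramified over $F((u))$. It is therefore pulled back from an equivariant torsor over $F$, and $\kappa$ is of the form $\kappa_\tau$. This proves Proposition 3.2, and with it Theorem 4.1. ∎
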